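# THE CROSSING NUMBER OF KNOTS IN BRIDGE POSITION

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A topological description of a knot $K$ usually suggests a diagram for it. How far can this diagram be from realising the crossing number $c(K)$? For connected sums, Lackenby [8] showed that the evident diagram is minimal up to a factor of 152, and Qiu and Wang [16] reduced the factor to 16. Lackenby [9] also bounded the crossing number of a satellite from below in terms of that of its companion. These theorems compare one unknown crossing number with another, and they say nothing about hyperbolic knots. In a different direction, Ito [5] showed that the genus determines the crossing number up to a factor depending on the braid index. In this paper, we determine the crossing number of every knot up to a factor depending only on its bridge number.

A *$b$-bridge sphere* for $K$ is a sphere $F$ that divides $(S^3,K)$ into two trivial $b$-string tangles. It presents $K$ as a *plat*, that is, as a braid on $2b$ strings closed off by $b$ caps and $b$ cups. The *length* $\ell(K,F)$ is the least number of crossings in a braid whose plat, together with its middle level sphere, is homeomorphic to $(S^3,K,F)$. In other words, it is the word length of the map that glues the two tangles together, minimised over the symmetries of the tangles.

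**Theorem 1.1.** *For each $b$ there is a constant $N$ with the following property. If $F$ is any $b$-bridge sphere for any non-trivial knot $K$, then*
$$\frac{\ell(K,F)}{N}\le c(K)\le \ell(K,F).$$

For $b=2$, this is a coarse form of the fact that the crossing number of a 2-bridge knot is the sum of the terms of its continued fraction. In general, no hypothesis is placed on the knot or on the sphere. The knot may be hyperbolic, composite or a satellite, and the sphere need not be minimal or have large distance.

The same proof applies to closed 3-manifolds. Let $\Delta(M)$ be the least number of tetrahedra in a triangulation of $M$. Fix a handlebody of genus $g\ge1$ and a finite generating set for the mapping class group of its boundary. For a genus $g$ Heegaard surface $F$ of $M$, let $\ell(M,F)$ be the least word length of a mapping class that glues the handlebody to its mirror image to give $(M,F)$.

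**Theorem 1.2.** *For each $g\geq 1$ there is a constant $N$ with the following property. If $F$ is any genus $g$ Heegaard surface for any closed orientable 3-manifold $M$, then*
$$\frac{\ell(M,F)+1}{N}\le\Delta(M)\le N\,(\ell(M,F)+1).$$

The closest earlier results are those of Lackenby and Purcell. They determined $\Delta(M)$ up to a bounded factor for hyperbolic surface bundles with fibre of given genus [11], and for elliptic and sol manifolds [12]. Their theorem on triangulations of products is an essential ingredient here.

Let $\Delta(S^3,K)$ be the least number of tetrahedra in a triangulation of $S^3$ containing $K$ as a subcomplex.

**Corollary 1.3.** *There are constants $N$, depending only on $b$ or $g$, such that:*

1. *a non-trivial knot with bridge number at most $b$ satisfies $c(K)/N\le\Delta(S^3,K)\le N\,c(K)$;*
2. *a non-trivial knot $K$ has at most $N^{c(K)}$ $b$-bridge spheres, up to homeomorphism;*
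3. *a closed orientable 3-manifold $M$ has at most $N^{\Delta(M)}$ genus $g$ Heegaard surfaces, up to homeomorphism.*

Statement (1) fails without the bound on the bridge number, as torus knots with consecutive Fibonacci parameters show. The finiteness in (3) is Waldhausen's conjecture, proved by Johannson [7] for Haken manifolds and by Li [13] for non-Haken ones. We use neither result. We do not compute our constants, and our results do not decide whether crossing number is exactly additive.

Here is an outline of the proof. A minimal diagram gives a triangulation of the knot exterior, in which we place the bridge sphere in almost normal form. (If it is weakly reducible, we first break it into simpler surfaces.) It may consist of a huge number of normal discs, most of them parallel. As in [8], the regions between parallel discs form an $I$-bundle. The key step in [8] was to arrange that this bundle lies over discs, so that short curves on the surface can avoid it. We have no such control for a bridge sphere.

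Our main observation is that short curves are not needed, because *shortest* curves will do. Parallel sheets of the surface are isometric, and two shortest paths cross at most once, however long they are. So if the surface is cut into discs along shortest paths, the patterns seen at the two ends of the $I$-bundle cannot differ much. This gives a new triangulation of comparable size in which the surface is a subcomplex. A thin position argument then does the same for a compression disc and, by induction, for spines of the two tangles. What remains is a product, and the theorem of Lackenby and Purcell converts its triangulation into a short braid.

Section 2 fixes our terminology and recalls the theorem on products. Section 3 contains the argument with shortest paths. Section 4 sets up a class of Heegaard splittings that includes bridge spheres. In Section 5 we find a suitable almost normal surface, and in Section 6 we use it to find a compression disc. The proofs are completed in Section 7.

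## 2. Cheap subsets of a 3-manifold

Manifolds are compact and, except for the bases of $I$-bundles, orientable. Triangulations are simplicial. Allowing non-simplicial ones would change $\Delta$ by a bounded factor. We often describe a triangulation by a cell structure. The *size* of a cell structure is the number of simplices in its barycentric subdivision, and subdividing once more gives a triangulation of comparable size.

We fix a bound on $b$ and $g$. We write $x\lesssim y$ if $x\le Cy$ for a constant $C$ depending only on this bound, and *bounded* means $\lesssim 1$. The surfaces that we cut along will have a bounded number of components, each of bounded Euler characteristic.

**Definition 2.1.** Let $M$ have a triangulation with $n$ tetrahedra. A subset $P$ of $M$ is *cheap* if $M$ has a triangulation with $\lesssim n$ tetrahedra in which $P$, and each of the original simplices of $\partial M$, is a subcomplex.

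The new triangulation need not be a subdivision of the old one. We may replace the old triangulation by the new one, provided that we do so a bounded number of times.

A graph in a surface $S$ is *filling* if it contains $\partial S$ and its complement consists of open discs. A *marking* is a filling graph with a bounded number of edges, once vertices of valence two are ignored. Up to homeomorphism there are finitely many markings.

**Lemma 2.2.**

1. *If $\Gamma\subset\Gamma'$ are filling graphs in $S$, then $S\times I$ has a cell structure with ends $\Gamma$ and $\Gamma'$ whose size is linear in the number of edges of $\Gamma'$. The arc $v\times I$ is an edge for each vertex $v$ of $\Gamma$.*
2. *Any filling graph contains a marking. This may be chosen to include a bounded number of prescribed vertices and disjoint cycles.*

*Proof.* For (1), take the product of the cell structure $\Gamma$ with $I$ and subdivide one end. For (2), repeatedly delete unprescribed edges that separate distinct complementary discs or end at an unprescribed vertex of valence one. An Euler characteristic count bounds what is left. $\square$

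In particular, suppose that $M$ is cut along a simplicial surface and that the pieces are retriangulated as in Definition 2.1. Then they can be reassembled at linear cost, by inserting collars pinched along the boundary of the surface. We will do this without further comment.

Let $S$ be connected with $\chi(S)\le0$. Let $\mathrm{Mod}(S)$ be its mapping class group, with the boundary fixed pointwise, and let $|\cdot|$ be a word length on it. Fix a triangulation of $S$, with 1-skeleton $\tau$. We say that a homeomorphism $\psi$ *fits* a marking $\Gamma$ if $\Gamma\cup\psi(\tau)$ is again a marking. By finiteness, each marking is fitted by a representative of some element of $\mathrm{Mod}(S)$.

**Theorem 2.3** (Lackenby–Purcell). *Let $\psi_0$ and $\psi_1$ represent elements of $\mathrm{Mod}(S)$ and fit markings $\Gamma_0$ and $\Gamma_1$. Suppose that $S\times[0,1]$ has a triangulation with $m$ tetrahedra in which $\Gamma_0\times\{0\}$, $\Gamma_1\times\{1\}$ and one vertical arc in each component of $\partial S\times[0,1]$ are subcomplexes. Then $|\psi_0^{-1}\psi_1|\lesssim m$.*

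We explain how this follows from the published statement, which is proved in [11] for closed surfaces of genus at least two and in [12] for the torus. That statement says that if a triangulation of $S\times[0,1]$ has $m$ tetrahedra and restricts to one-vertex triangulations at its ends, then these are related by $\lesssim m$ flips. The flip graph is quasi-isometric to $\mathrm{Mod}(S)$. By Lemma 2.2, we can add collars of size $\lesssim m$ that change the ends, by way of $\Gamma_i$ and $\Gamma_i\cup\psi_i(\tau)$, to the images under $\psi_i$ of a fixed one-vertex triangulation. This gives the closed case.

If $S$ has boundary, attach $(\text{one-holed torus})\times[0,1]$ to each vertical annulus. Because of the simplicial vertical arcs, this costs $\lesssim m$ tetrahedra. Now apply the closed case. It suffices, because $\mathrm{Mod}(S)$ is undistorted in the mapping class group of the closed surface, by the distance formula of Masur and Minsky [14].

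**Corollary 2.4.** *Let $S\times[0,1]$ be triangulated with its ends as subcomplexes. Given a bounded number of interior vertices of one end, there is a cheap system of arcs from them to the other end that is vertical in some product structure.*

*Proof.* Let $m$ be the number of tetrahedra. Choose the product structure so that a simplicial spanning arc of each boundary annulus is vertical. We may take the generators of $\mathrm{Mod}(S)$ to be Dehn twists supported away from a disc that contains as many vertices $v_j$ of $\tau$ as we need. Choose simplicial markings $\Gamma_0,\Gamma_1$ of the ends, containing the given vertices. By finiteness, we may choose $\psi_i$ to fit $\Gamma_i$ and to take the $v_j$ to vertices of $\Gamma_i$, these being the given vertices at the given end.

By Theorem 2.3, $\psi_0^{-1}\psi_1$ is a word of length $\lesssim m$. For each letter $h$, take the layer that Lemma 2.2 provides for $\tau\subset\tau\cup h(\tau)\supset h(\tau)$. Stack these layers, and add collars leading to the original triangulations of the ends. This rebuilds $S\times[0,1]$ with size $\lesssim m$, and the $v_j$ trace out simplicial vertical arcs. On each boundary annulus, the old and new cell structures contain the same spanning arc, so one more collar restores the old one. $\square$

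## 3. Normal surfaces and shortest paths

A surface is *almost normal* if it is normal apart from one *exceptional piece* in one tetrahedron. This piece is an octagon, or two normal discs joined by a tube parallel to an edge. An *edge compression* is a disc in that tetrahedron, with interior disjoint from the surface, bounded by an arc in an edge and an arc in the exceptional piece. There is one on each side of an octagon, and one on the outside of a tube.

**Theorem 3.1.** *Let $Y$ be a normal or almost normal surface in a triangulated 3-manifold $M$, meeting each edge of $\partial M$ at most once. Suppose that $Y$ has bounded topology and no sphere or disc components, and that the manifold $M'$ obtained by cutting $M$ along $Y$ is irreducible. Then $Y$ is cheap.*

The rest of this section is the proof. Let $n$ be the number of tetrahedra. Give $M$ the dual handle structure, with a 0-, 1-, 2- or 3-handle for each tetrahedron, face, edge or vertex. (Simplices in $\partial M$ give halves of handles.) Cutting along $Y$ gives a handle structure on $M'$. The piece just outside a tube is a solid torus, but we still call it a 0-handle.

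A *parallelity handle* is a handle of $M'$ lying between two parallel discs of $Y$. These handles miss $\partial M$. Their union is an $I$-bundle over a surface, whose horizontal boundary lies in the two copies of $Y$ in $\partial M'$ [8, Lemma 5.3]. It is attached to the other handles along its vertical boundary, in the manner of a 2-handle. The other handles have total size $\lesssim n$.

We first fill in trivial holes, as in [8, Section 5]. Let $\mathcal B$ be a component of the bundle, and let $V$ be one of its vertical boundary annuli. Suppose that both curves of $\partial V$ bound discs in the copies of $Y$ with interiors disjoint from $\mathcal B$. By irreducibility, $V$ and these discs bound a ball in $M'$, on the side away from $\mathcal B$. We call this ball a *hole* of $\mathcal B$, unless it contains a 0-handle adjacent to the exceptional piece. The union $\overline{\mathcal B}$ of $\mathcal B$ and its holes is again an $I$-bundle. Its base $\overline B$ is obtained from the base $B$ of $\mathcal B$ by attaching discs.

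**Lemma 3.2.** *Each $\overline B$ has bounded topology. Any two of the bundles $\overline{\mathcal B}$ are disjoint or nested.*

*Proof.* The horizontal boundary of $\mathcal B$ has at most two components and lies in a surface of bounded topology. So it has bounded genus, and all but a bounded number of its boundary curves bound complementary discs. The exceptional piece disqualifies at most two balls. This proves the first statement.

The second can fail only if each of two components lies in a hole of the other. These two holes would then cover a component of $M'$. Its boundary would be covered by discs in $Y$ with disjoint boundaries, and so $Y$ would have a sphere component. $\square$

We call the maximal $\overline{\mathcal B}$ the *filled bundles*.

Next we give $Y$ a Riemannian metric. Choose a metric on each kind of piece in which a neighbourhood of the boundary is flat, each normal arc is a geodesic of length one and each corner is a right angle. For triangles and quadrilaterals, choose it to be invariant under all symmetries. The result has cone points where $Y$ meets the edges, and the cone angle depends only on the edge. Smooth each cone point in a small, rotationally symmetric way that depends only on the angle. Position the handles so that they meet $Y$ in polygons whose sides are straight arcs in the flat part, placed in the same way at every corner and along every normal arc.

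The $I$-fibres now give an isometry between the two horizontal faces of each parallelity handle. So each base $B$ has a metric for which the two-to-one projection from the horizontal boundary is a local isometry.

Say that an arc is *tight* if each of its subarcs is the unique shortest path in $Y$ between its endpoints. Let $A\subset Y$ be the union of the boundaries of the horizontal faces of all non-parallelity handles, on both sides of $Y$. Add a fixed piecewise geodesic spanning arc of the tubed piece, if there is one, and a point in each component of $Y$ that $A$ would otherwise miss. Then $A$ is a union of $\lesssim n$ tight arcs. It contains $\partial Y$, and it contains the boundary of the horizontal boundary of each $\mathcal B$.

**Lemma 3.3.** *There is a filling graph $\Gamma$ in $Y$ that contains $A$ and has $\lesssim n$ edges, all of them tight.*

*Proof.* We use a greedy construction, as in [2]. The space $H_1(Y,A;\mathbb Z_2)$ has dimension $\lesssim n$. Choose a basis by repeatedly taking a shortest path, with endpoints on $A$, whose class is not in the span of those already chosen. Both halves of such a path are shortest paths from its midpoint to $A$. Otherwise its class would be the sum of the classes of two shorter paths, and one of these would lie outside the span.

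A shortest path from a point to $A$ is an unbroken geodesic, so it is determined by any of its non-trivial subarcs. Splicing therefore shows two things. Every proper subarc of such a path is tight, and two such paths either are nested or meet only at common endpoints.

Let $\Gamma$ be the union of $A$ and the chosen paths, with each half subdivided once. It has $\lesssim n$ edges, and they are tight. Since $H_1(Y,\Gamma;\mathbb Z_2)=0$, it is filling. $\square$

The edges of $\Gamma$ may be arbitrarily long. The next lemma shows that this does not matter.

**Lemma 3.4.** *Let $p$ be the projection from the horizontal boundary of a filled bundle to its base $\overline B$. Then $\overline B$ has a marking $\gamma$ such that $p^{-1}(\gamma)$ meets each edge of each copy of $\Gamma$ in a bounded number of points and arcs.*

*Proof.* Let $H=p^{-1}(B)$ and $\Lambda=p(\Gamma\cap H)$. As $\Lambda$ is a finite union of geodesic arcs, it is a finite graph. It fills $B$, and hence $\overline B$, because $\Gamma\cap H$ fills $H$. Give its edges their Riemannian lengths, pick a root, and take a tree of shortest paths in $\Lambda$ from the root.

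Let $\alpha$ be a lift to $H$ of a path in this tree starting at the root. Then $\alpha$ is a shortest path in $p^{-1}(\Lambda)$. Suppose that it meets an edge $e$ of $\Gamma\cap H$ at points $x$ and $y$. Since $e\subset p^{-1}(\Lambda)$, the part of $\alpha$ between $x$ and $y$ is no longer than the part of $e$ between them. Since $e$ is tight, the two parts coincide. So $\alpha\cap e$ is connected.

By Lemma 3.2, a bounded number of the fundamental cycles of the tree generate $H_1(\overline B;\mathbb Z_2)$. Each uses two paths from the root and one more edge of $\Lambda$. Take these paths and edges, together with $\partial\overline B$ and a path from the root to each component of $\partial\overline B$. Their union is connected and carries $H_1(\overline B;\mathbb Z_2)$, so it is filling. It has the required intersection property, and so does a marking $\gamma$ inside it. $\square$

*Proof of Theorem 3.1.* We build a cell structure on $M'$. The handles outside the filled bundles are not parallelity handles, so they have total size $\lesssim n$. Give each filled bundle the cells that are the $I$-bundles over the cells of $\gamma$. Subdivide the two copies of $Y$ by the graph $\Gamma'$ consisting of the two copies of $\Gamma$ and all the graphs $p^{-1}(\gamma)$. The filled bundles are disjoint, so by Lemma 3.4, $\Gamma'$ is a filling graph with $\lesssim n$ edges. Hence this cell structure has size $\lesssim n$.

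Now recover $M$ by inserting a collar $Y\times[-1,1]$, pinched along $\partial Y$. Give it the product cell structure over $\Gamma$, with its ends subdivided by $\Gamma'$. $\square$

We record one feature of this construction for Section 6. The handles outside the filled bundles, and the $I$-bundles over the cells of each $\gamma$, are all subcomplexes.

## 4. Heegaard splittings with sutures

To treat bridge spheres and closed Heegaard surfaces together, we allow Heegaard surfaces to have boundary, as Casson and Gordon do [1].

**Definition 4.1.** A *sutured manifold* is a connected irreducible 3-manifold $M$, other than the 3-sphere or the 3-ball, with a possibly empty multicurve $s$ dividing $\partial M$ into surfaces $R_-$ and $R_+$. We require each curve of $s$ to be homotopically non-trivial in $M$. A *Heegaard surface* is a connected surface $F$ with $\partial F=s$ that divides $M$ into a lower and an upper *compression body* $W_-$ and $W_+$. This means that $W_\pm$ is a regular neighbourhood of $R_\pm\cup\Sigma_\pm$, pinched along $s$. Here the *spine* $\Sigma_\pm$ is a graph whose vertices of valence one are exactly its points on $R_\pm$.

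We say that $F$ is *strongly irreducible* if there are no disjoint essential discs in $W_-$ and $W_+$ with boundary in $F$. This includes the case where one side is a product.

A surface is *derived* from $F$ if it is obtained by isotopies and compressions, with spheres discarded as they appear. We allow inessential compressions. The derived surface is *lower* or *upper* according to the side on which the first essential compression occurs.

**Lemma 4.2.** *Let $F$ be strongly irreducible. Then every derived surface is lower, upper or isotopic to $F$. A lower surface is obtained by compressing into $W_-$ only, and it is incompressible on its upper side. The region above it is a sutured manifold in which $F$ is a strongly irreducible Heegaard surface. The analogous statements hold for upper surfaces.*

*Proof.* Suppose that $G$ is obtained by compressing $F$ into $W_-$. The region below $G$ consists of compression bodies, and the region above has $F$ as a Heegaard surface. By Haken's lemma, in the form [1, Lemma 1.1], an essential sphere in the latter region, or a compression disc for $G$ in it, would give disjoint essential discs on the two sides of $F$. So the next essential compression of $G$ is also downwards. Since all the regions are irreducible, an inessential compression is an isotopy. $\square$

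We now recall amalgamation ([18]; see also [10, Section 3]). Suppose that a surface $S$ with $\partial S=s$ cuts $M$ into a lower part $M_1$ and an upper part $M_2$, and that each of their components has a Heegaard surface. Extend the lower spine of $M_2$ downwards from $S$, by vertical arcs in the product between the spines of $M_1$, and add the lower spine of $M_1$. Extend the upper spine of $M_1$ upwards in the same way. The resulting graphs are spines of a Heegaard surface for $M$, the *amalgamation*. Up to isotopy, it does not depend on the choice of spines or of product structures.

**Theorem 4.3** (Casson–Gordon, Waldhausen). *If $F$ is not strongly irreducible, then either it is a stabilisation, or it is an amalgamation along an incompressible surface $S$ without sphere components. In both cases, the Heegaard surfaces from which it is built have larger Euler characteristic than $F$.*

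This is the content of the proof of [1, Theorem 3.1], which applies unchanged in the presence of sutures. One chooses non-empty disjoint systems of essential discs on the two sides. Let $S$ be the result of compressing along both, and choose the systems to minimise the sum of $1-\chi$ over the non-sphere components of $S$. If some sphere component involves discs from both sides, then $F$ is reducible, and hence a stabilisation [21]. Otherwise one discards the spheres. If what remains were compressible, [1, Lemma 1.1] would give systems with a smaller sum.

We say that $F$ *has cheap spines* if, after an isotopy, $\Sigma_-\cup\Sigma_+$ can be chosen to be cheap.

**Lemma 4.4.** *The property of having cheap spines is preserved by stabilisation, and by amalgamation along a simplicial surface.*

*Proof.* The complement of a regular neighbourhood of the spines and of $R_\pm$ is a triangulated product of comparable size. A spine has a bounded number of endpoints, so Corollary 2.4 provides the vertical arcs needed for an amalgamation. For a stabilisation, take one cheap vertical arc, remove a small subarc, and attach two linked loops to the free ends. $\square$

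Finally, we prepare a triangulated sutured manifold for normal surface theory. Subdivide barycentrically twice, and push $s$ slightly into $R_-$. It becomes a normal multicurve meeting each edge at most once. The boundary vertices on the two sides of $s$ span two subcomplexes, and the frontiers of their neighbourhoods are normal surfaces parallel to $R_-$ and $R_+$. Apart from spheres, our surfaces will have boundary normally parallel to $s$. So the usual normalising moves never involve a boundary edge, and the following standard facts hold just as for closed surfaces ([6], [19], [20]). The *weight* of a surface is its number of intersections with the edges.

- **(N1)** A surface can be made normal by isotopies and compressions, without increasing its weight.
- **(N2)** An almost normal surface with an edge compression on one side can be made normal by isotopies and compressions into that side.

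In both cases, components inside a tetrahedron are compressed and discarded, and the surface never crosses a normal surface from which it was initially disjoint.

## 5. Almost normal surfaces between barriers

Rubinstein [17] and Stocking [19] proved that a strongly irreducible Heegaard surface of a closed irreducible 3-manifold is isotopic to an almost normal surface, in any triangulation. We need a version that allows sutures, applies within a single compression body, and controls what lies below the surface. The proof follows the thin position arguments of [3], [20] and [19].

**Proposition 5.1.** *Let $F$ be a strongly irreducible Heegaard surface for a triangulated sutured manifold $M$ with $\partial M\neq\emptyset$. Suppose that $W_-$ is not a product. Then $F$ is isotopic to an almost normal surface $Y$ such that no normal surface below $Y$ is parallel to $Y$.*

*Proof.* **Step 1: barriers.** We choose normal surfaces $G_-$ and $G_+$ such that $F$ is a Heegaard surface for the region $Z$ between them. Initially, let $G_-$ be parallel to $R_-$. This is a lower surface, possibly empty. If $F$ is isotopic to a normal surface, let $G_+$ be such a surface, chosen so that every normal surface below it and parallel to it is normally parallel to it. Otherwise, let $G_+$ be parallel to $R_+$.

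Whenever $Z$ contains a normal lower surface that is not normally parallel to $G_-$, make it the new $G_-$. Do the same for upper surfaces and $G_+$. Disjoint normal surfaces leave at most six pieces of a tetrahedron that do not lie between parallel discs. So the choice of $G_+$ is possible, and the process stops. We then have:

> $(*)$ A normal surface derived from $F$ in $Z$ is normally parallel to $G_-$ if it is lower, and to $G_+$ otherwise.

It suffices to find an almost normal copy $Y$ of $F$ in $Z$. For suppose that a normal surface below $Y$ is parallel to it. Then $G_+$ is a copy of $F$, and $Y$ lies between two normally parallel copies of $G_+$. But such a region contains no octagon, and a tubed surface in it has smaller Euler characteristic than $F$.

**Step 2: spheres.** Suppose that $Z$ contains a normal sphere. Then some normal sphere is joined to $G_-\cup G_+$ by an arc of an edge. If $Z$ contains vertices, we can use a vertex link. If not, this follows because $Z$ is connected and any two normal discs on the same piece of a tetrahedron are joined by such an arc.

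The sphere bounds a ball, so tubing along the arc gives an almost normal copy of $G_-$ or $G_+$. If this is a copy of $F$, we are done. Otherwise, normalise it towards the rest of $Z$, using (N2). By Lemma 4.2 this is an isotopy. The sphere lies between the old barrier and the new normal surface, which contradicts $(*)$.

So we may assume that $Z$ contains no normal spheres, and hence no vertices. It contains no sphere with an octagon either, since applying (N2) to the outside of one would give a normal sphere.

**Step 3: the sweepout.** The edges meet $Z$ in a collection of arcs $E$. Sweep out $Z$ by copies $F_t$ of $F$, for $0<t<1$, running from the lower spine to the upper spine. The arcs of $E$ in $\partial M$ are vertical. Choose the sweepout so that $E$ is in thin position [3], and so that it is generic with respect to the faces. We may arrange that each non-empty spine crosses a face. We may also arrange that some face leaves $E$ downwards at each maximum and upwards at each minimum.

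The *curves* of $F_t$ are the components of $F_t\cap\partial\sigma$, for all tetrahedra $\sigma$. We regard them as pushed slightly into $\sigma$, so that they are disjoint. Let $\widehat F_t$ be the surface obtained by taking a disc in $\sigma$ for each curve that meets $E$. Apart from its spheres, $\widehat F_t$ is derived from $F$: compress along all the curves, and then compress away what is left inside the tetrahedra. If no curve is essential in $F_t$, this derived surface is a copy of $F$, because $F$ does not lie in a ball.

An *upper* or *lower arc* is a component of $E-F_t$ that lies above or below $F_t$ and has both endpoints on $F_t$. It is *local* for a curve if both its endpoints lie on that curve. If some curve meets an edge twice, then a closest such pair of points bounds a local arc. This is because any other curve in that tetrahedron passes between the two points an even number of times. So if there are no local arcs, then $\widehat F_t$ is normal.

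A local arc and a subarc of its curve bound a disc in the boundary of a component of $\sigma\cap Z$. Pushing this slightly into $\sigma$ gives a disc across which the local arc can be isotoped onto $F_t$, without disturbing the rest of $E$.

Suppose that there are local arcs of both kinds. Their discs can be chosen to be disjoint, or to share just one endpoint, unless the arcs are local for the same curve and their four endpoints alternate around it. Thin position forbids such a pair of discs. So only one curve $c$ has local arcs, and it has them on both sides. We claim that $c$ bounds an octagon.

No face contains a non-normal arc, since an outermost one would give a local arc for curves in two tetrahedra. So $c$ is a normal curve of length at least eight. Any other non-triangular normal curve in its tetrahedron would be parallel to $c$, and would prevent local arcs on one side of $c$. So the points of $c$ on each edge are consecutive. Three of them would give an upper and a lower local arc with a common endpoint, so there are at most two. This proves the claim, and shows that $\widehat F_t$ is almost normal.

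**Step 4: a thick level.** Suppose that some minimum of $E$ is followed immediately by a maximum, and consider the interval of $t$ between them. At its start there is a lower local arc, and at its end there is an upper one.

The set of local arcs changes only at a saddle between two distinct arcs in a face. In each of the two adjacent tetrahedra, two curves then merge or one curve splits. Merging preserves local arcs. So if the two tetrahedra behave alike, one of the sets of local arcs before and after the saddle contains the other.

Suppose that they behave differently. Two of the four endpoints of the arcs lie on the same edge, so the face contains a non-normal arc on at least one side of the saddle. An outermost one gives an arc that is local in both tetrahedra. It is therefore still local on the other side of the saddle.

Thus we never pass directly from having only lower local arcs to having only upper ones. So some $F_t$ in the interval has local arcs of both kinds or of neither. By Steps 2 and 3, $\widehat F_t$ is derived from $F$, and is normal or has one octagon.

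If it is normal, then by $(*)$ it is normally parallel to $G_-$ or $G_+$. In the first case, each arc of $E$ meets $F_t$ once for each of its endpoints on $G_-$, so there are no lower arcs. In the second case, there are no upper arcs. Both are impossible between a minimum and a maximum.

So $\widehat F_t$ has an octagon. If it is lower, normalising it upwards gives, by Lemma 4.2, a normal lower surface separated from $G_-$ by the octagon. This contradicts $(*)$. Similarly, it is not upper. Hence it is the required copy of $F$.

**Step 5: no thick level.** Otherwise, all maxima of $E$ lie below all minima. Suppose first that the lowest critical point is a maximum, or that there are no critical points. Increase $t$ from $0$. Until a local arc appears, $\widehat F_t$ is normal and meets each edge as often as $G_-$ does. So it is normally parallel to $G_-$. As $G_-$ is not a copy of $F$, some curve of $F_t$ is essential.

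A curve that is innermost among the essential curves on a component of $\sigma\cap Z$ bounds a disc, disjoint from $E$, whose interior meets $F_t$ only in inessential curves. It therefore bounds a disc in one of the compression bodies. By strong irreducibility, this is the same compression body for all such curves. Call it the *side* of $F_t$. For small $t$ the side is the lower one, because the lower spine crosses a face.

We claim that the side cannot switch, up to and including the saddle at which the first local arc appears. Each saddle in this range involves a closed curve in a face, or joins two normal arcs that belong to distinct triangles or quadrilaterals. So curves merge in both adjacent tetrahedra, or split in both. If there is an essential curve in a tetrahedron at the merged level, then there is one in the same tetrahedron at the split level. Curves in one tetrahedron at the two levels can be made disjoint in $F$. So strong irreducibility proves the claim.

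For $t$ near $1$, either the side is the upper one or there are no essential curves. So a local arc must appear if there are no critical points. If there is a maximum, one appears before it is reached. Take $t$ just after the first local arc appears. This is an upper arc.

Suppose that $F_t$ has an essential curve. Push the disc bounded by an innermost one further into its tetrahedron than the disc of the local arc. Use the latter disc to reduce the weight by two, and then compress using the former. The result is a lower surface with smaller weight than $G_-$. Normalising it by (N1) contradicts $(*)$.

So no curve is essential, and $\widehat F_t$ is a copy of $F$. It is obtained from a parallel copy of $G_-$ by adding a tube along the arc of the saddle, which joins two normal arcs in a face. Pushing this tube into a tetrahedron makes the surface almost normal.

Finally, if $E$ has only minima, run the same argument downwards from $t=1$. The only difference is that $G_+$ might be a copy of $F$. In that case no curve is essential before the first local arc appears, nor after the merging that creates it, and the previous paragraph applies at once. $\square$

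## 6. Finding a cheap compression disc

If the surface $Y$ of Proposition 5.1 is normalised downwards, it must eventually compress. This may take a huge number of steps. We shorten the process by crossing each filled bundle in a bounded number of steps.

**Proposition 6.1.** *Under the hypotheses of Proposition 5.1, $F$ can be isotoped so that $F\cup D$ is cheap for some essential disc $D$ in $W_-$.*

*Proof.* Apply the construction of Section 3 to $Y$, and let $W$ be the compression body below $Y$. Suppose first that $Y$ has a tube whose meridian disc $D$ lies in $W$. Then $D$ is essential, since otherwise compressing along it would give a normal surface below $Y$ and parallel to it. It lies outside the filled bundles, so $Y\cup D$ is cheap. We may therefore assume that $Y$ has an edge compression in $W$. This too lies outside the filled bundles.

Give $W$ a new handle structure. Keep the handles outside the filled bundles. In each filled bundle, take a 0-, 1- or 2-handle for each interior vertex, interior edge or complementary disc of $\gamma$, ignoring vertices of valence two. Slide the ends of the interior edges along $\partial\overline B$ so that the new 1-handles are attached to 0-handles. By the remark at the end of Section 3, all these handles are subcomplexes of a triangulation with $\lesssim n$ tetrahedra.

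The *pattern* of a 0-handle is the thickened graph in its boundary formed by the discs where 1-handles are attached and the strips where 2-handles are attached. It has bounded size. A strip is a *bridge* if the same complementary region lies on both its sides. A strip next to a 3-handle is never a bridge. We use two moves.

**(A)** Suppose that a disc in a 0-handle has boundary that crosses one strip once and otherwise misses the pattern. Such a disc exists whenever there is a bridge. Cut along the disc, and delete the 2-handle containing the strip. This removes a ball that meets the upper boundary in a disc, so it changes the upper boundary by an isotopy.

**(B)** If a pattern is disconnected, take a disc in the 0-handle separating its components. If the disc is essential, stop. Otherwise it cuts off a ball, which we discard. This too changes the upper boundary by an isotopy.

Start with move (A) along the edge compression, and continue for as long as possible. Each of the initial 0-handles is cut a bounded number of times, along discs that can be taken from a fixed finite list. So if we stop at an essential disc, then that disc and the current upper boundary are together cheap, as required.

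Suppose that we never do. Then at the end every pattern is connected and has no bridge. No 1-handle carries exactly one strip, since that strip would give a bridge. No 1-handle carries none, since it would form a ball component together with its 0-handles. It follows that each filled bundle has either been removed entirely or been left untouched.

We claim that the final upper boundary is normal. Over an untouched filled bundle it agrees with $Y$, and it does not include the exceptional piece there. In a remaining 1-handle dual to a face, it runs between distinct edges, so it gives normal arcs. In a remaining 0-handle outside the filled bundles, it consists of discs, each of which runs along any strip at most once. Distinct strips of such a 0-handle come from distinct edges of the tetrahedron. (For the 0-handle next to an octagon, this becomes true after the first move.) So each disc meets each edge at most once, and is normal.

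We have found a normal surface below $Y$ and parallel to it, contrary to Proposition 5.1. $\square$

## 7. Proof of the main theorems

### 7.1. Cheap spines

**Lemma 7.1.** *Let $W$ be one of the compression bodies of a Heegaard surface of bounded topology, with any triangulation. Then $W$ has a cheap spine.*

*Proof.* We use induction on minus the Euler characteristic of the upper boundary. If $W$ is a product, the spine is empty. Otherwise, regard $W$ as a sutured manifold with a Heegaard surface parallel to its upper boundary. By Proposition 6.1, we may retriangulate so that a copy of this surface, and an essential disc $D$ below it, are subcomplexes.

Cut the region below this copy along $D$, giving $W'$. If $W'$ is a ball, retriangulate it as a cone. The arc dual to $D$ and two cone edges then form a spine of the solid torus $W$. Otherwise, the components of $W'$ have cheap spines by induction. Extend the arc dual to $D$ at both ends by the cheap vertical arcs of Corollary 2.4. Together with the spines of $W'$, this is a cheap spine of $W$. $\square$

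**Theorem 7.2.** *In a triangulated sutured manifold, every Heegaard surface $F$ of bounded topology has cheap spines.*

*Proof.* We use induction on $-\chi(F)$. Suppose that $F$ is strongly irreducible. If both sides are products, there is nothing to prove. Otherwise $F$ is cheap after an isotopy. When $\partial M\ne\emptyset$, this follows from Proposition 6.1, after exchanging the two sides if necessary. When $M$ is closed, it follows from the theorem of Rubinstein and Stocking and Theorem 3.1. Now cut along $F$ and apply Lemma 7.1 to both sides.

If $F$ is not strongly irreducible, apply Theorem 4.3. A stabilisation is dealt with by induction and Lemma 4.4. In the case of an amalgamation, the incompressible surface $S$ is isotopic to a normal surface by (N1), and its complement is irreducible. So $S$ is cheap by Theorem 3.1. Make it simplicial, apply the inductive hypothesis to the pieces, and use Lemma 4.4.

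The depth of the induction is bounded, and so the final constant is bounded too. $\square$

### 7.2. Proof of Theorem 1.1

A plat is a diagram, so $c(K)\le\ell(K,F)$. Also, $n=\Delta(S^3,K)$ is at most a constant times $c(K)$ [4]. So it suffices to prove that
$$\ell(K,F)\lesssim n.$$

The exterior $X$ of $K$ has a triangulation with $\lesssim n$ tetrahedra in which $2b$ disjoint meridians are simplicial. After an isotopy, these form the boundary of the planar surface $P=F\cap X$. They divide $\partial X$ into annuli, which we assign alternately to $R_-$ and $R_+$. The exterior of a trivial tangle is obtained from collars on its $b$ annuli by attaching $b-1$ 1-handles. So $X$ is a sutured manifold, and $P$ is a Heegaard surface for it.

By Theorem 7.2, we may retriangulate $X$ with $\lesssim n$ tetrahedra so that it is the union of three subcomplexes $X_-$, $P\times[0,1]$ and $X_+$. Here $X_\pm$ is a regular neighbourhood of $R_\pm\cup\Sigma_\pm$, and $\Sigma_\pm$ is simplicial. Discs dual to $b-1$ suitable edges of $\Sigma_\pm$ separate the strings of the corresponding tangle from one another, and they have simplicial boundaries. Choose a simplicial marking $\Gamma_\pm$ of each end of $P\times[0,1]$ that contains these boundaries.

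The marking and its distinguished curves determine the tangle. So, up to homeomorphism, there are finitely many possibilities for the tangle together with its marking. Hence we can identify the two tangles with the standard cups and caps, by homeomorphisms whose restrictions $\phi_-$ and $\phi_+$ to $P$ fit $\Gamma_-$ and $\Gamma_+$.

Choose the product structure so that a simplicial spanning arc of each boundary annulus is vertical. The maps $\phi_\pm$ may permute the components of $\partial P$, but we can correct this by composing with homeomorphisms from a fixed finite set. Theorem 2.3 now shows that the gluing map $\phi_-^{-1}\phi_+$ is a product of $\lesssim n$ homeomorphisms from a fixed finite set. Each of these, viewed as a mapping class of the sphere with $2b$ marked points, is given by a fixed braid. Concatenating these braids gives a plat for $(S^3,K,F)$ with $\lesssim n$ crossings. $\square$

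### 7.3. Proof of Theorem 1.2

Inserting one layer from Lemma 2.2 for each letter of the gluing map shows that $\Delta(M)\lesssim\ell(M,F)+1$.

For the other inequality, suppose first that $M$ is irreducible and is not $S^3$. By Theorem 7.2, $M$ has a triangulation with $\lesssim\Delta(M)$ tetrahedra in which spines of both handlebodies are simplicial. The complement of their regular neighbourhoods is $F\times[0,1]$. Choose a simplicial marking of each end that contains a complete system of meridians of the adjacent handlebody. There are finitely many handlebodies with such a marking, up to homeomorphism. So each is identified with the model handlebody, or its mirror image, by a map that fits the marking. Theorem 2.3 gives $\ell(M,F)\lesssim\Delta(M)$.

In general, Haken's lemma expresses $(M,F)$ as a connected sum of at most $g$ splittings $(M_i,F_i)$ of prime manifolds. Splittings of $S^3$ and $S^2\times S^1$ are standard [21], so they have bounded length.

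For the other summands, $\Delta(M_i)\lesssim\Delta(M)$. Indeed, Matveev's complexity is at most $\Delta$ and is additive under connected sum. For closed irreducible manifolds, with three exceptions, it equals the least size of a possibly non-simplicial triangulation [15]. So the gluing map of each $(M_i,F_i)$ may be taken to be a word of length $\lesssim\Delta(M)$ in Dehn twists supported away from a fixed disc. Forming the connected sum along these discs, the product of the words is a gluing map for $(M,F)$. $\square$

### 7.4. Proof of Corollary 1.3

Section 7.2 shows that $c(K)\le\ell(K,F)\lesssim\Delta(S^3,K)\lesssim c(K)$, which is (1). Statements (2) and (3) follow from Theorems 1.1 and 1.2, because the number of words of length at most $m$ in a finite alphabet is at most exponential in $m$. $\square$
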